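\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sD}{\sigma_{\mathrm D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
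\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\Big\langle #1\Big\rangle}
\title{An Exponential Upper Bound on the Localization Scale\\
of the Block Anderson Model in Two Dimensions\\ with Cauchy Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider real symmetric nearest-neighbor operators on $\Z^2$ with $W$
orbitals per site and an independent Cauchy potential on each orbital. We prove
that, at every energy, the localization length is at most $\exp(C\sD)$ times a
polynomial in the parameters, where $\sD$ is the Drude conductance and $C$ is an
absolute constant. This is the order predicted by the scaling theory of
localization. For the Anderson model with Cauchy disorder of strength
$\lambda\le1$, the bound is $\exp(C/\lambda)$. For the block model with
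hopping-to-disorder ratio $g$, it is $(2W)^C\exp(CWg^2)$. The main step is a
nonperturbative form of weak localization: the mean conductance of a square of
side $L$ is at most $\sD-c\log L$, from a polynomial scale up to the scale
$\exp(\sD)$.
\end{abstract}

\tableofcontents

\section{Introduction}

How far can an eigenfunction of a weakly disordered Hamiltonian \cite{Anderson}
extend? The scaling theory of Abrahams, Anderson, Licciardello and Ramakrishnan
\cite{AALR} answers in terms of the classical, or Drude, conductivity $\sD$. In
a wire the predicted localization length $\xi$ is proportional to $\sD$. In the
plane, for a real Hamiltonian, interference should lower the conductance of a
square of side $L$ to $\sD-c\log L$. This effect, called weak localization
\cite{GLK,LR}, leads to the prediction
\begin{equation}\label{eq:prediction}
 \log\xi\asymp\sD .
\end{equation}
The classical proofs of multidimensional localization \cite{FS,AM} require
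strong disorder or an energy near a spectral edge, and do not reach large $\sD$.

The one-dimensional prediction is now a theorem for several models with $W$
orbitals. Building on Yau--Yin \cite{YY} and Drogin \cite{Drogin}, Yin
\cite{Yin} showed that bulk eigenvectors of the block Anderson model with GUE
blocks and coupling $g$ occupy $\max\{1,Wg^2\}$ blocks of a long chain, up to
small powers of $W$.

In two dimensions, the quantitative results at weak disorder are lower bounds.
Polynomial lower bounds were proved for the Anderson model by
Schlag--Shubin--Wolff \cite{SSW} and Black--Drogin--Hern\'andez \cite{BDH}, and
for a block Anderson model by Fu \cite{Fu}. For complex Gaussian band matrices
of width $W$, Dubova--Yang--Yau--Yin \cite{DYYY} obtained a superpolynomial
lower bound, which Lai--Yang \cite{LY} raised to $\exp(W^{1-\eps})$. In the
other direction, a recent preprint of OpenAI \cite{OpenAI} establishes pure
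point spectrum at every disorder for uniformly distributed potentials. Its
central step shows by contradiction that a limiting conductance vanishes. As
noted in \cite{LY}, it supplies no quantitative bound on $\xi$. We know of no
earlier explicit upper bound on $\xi$ inside the band at weak disorder, for any
single-site law.

Here we prove the upper bound in \eqref{eq:prediction} for Cauchy disorder. The
theorem is uniform in the number of orbitals, the coupling, the energy, and an
arbitrary real symmetric background. It includes the Lloyd model \cite{Lloyd}
and a two-dimensional real analogue of the block model in \cite{Yin}.

We represent the sample by a scattering matrix between absorbing coordinates,
which act as voltage probes \cite{Buttiker}. A single probe is equivalent to a
uniformly random reflection phase \cite{FSPB}, that is, to a Cauchy potential.
Closing a probe therefore cannot increase the mean Dirichlet energy of the
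transmission probabilities. This comparison, and the plan of deducing
localization from a small affine energy, appear in \cite{OpenAI}. We close the
probes continuously by Brownian motions; a Brownian interpolation of the Cauchy
model is also studied by Sabot \cite{Sabot}. Our main addition is a lower bound
of the predicted order on the energy lost at each scale. It combines adaptive
closing rates, a Bochner inequality, and an entropy estimate in the spirit of
the entropy method for random walks \cite{KV,BDKY}. The last step uses the
fractional-moment method \cite{AM,Aizenman,ASFH}.

\subsection{The model}

Let $W\ge1$ be an integer and $g>0$. Points $a\in\Z^2$ are called blocks, and
points $x=(a,i)\in\Z^2\times\{1,\dots,W\}$ are called coordinates. We write
$[x]=a$, and identify a set of blocks with the set of its coordinates. The
symbols $|x-y|$ and $|x-y|_\infty$ denote the Euclidean and maximum distances
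between $[x]$ and $[y]$. Let $K$ be a deterministic real symmetric matrix whose
$W\times W$ blocks satisfy
\begin{equation}\label{eq:K}
 K_{aa'}=0\quad(|a-a'|>1),\qquad \|K_{aa'}\|\le g\quad(|a-a'|=1).
\end{equation}
The onsite blocks $K_{aa}$ are arbitrary. Let $(\omega_x)$ be independent, with
density $\pi^{-1}(1+\omega^2)^{-1}$, and set
\begin{equation}\label{eq:model}
 H\coloneqq K-\diag(\omega_x).
\end{equation}
The minus sign does not affect the law. For a finite set $\Omega\subset\Z^2$,
let $H_\Omega$ be the restriction of $H$ to $\Omega$, and let
$G_\Omega(x,y;E)$ be the entries of $(H_\Omega-E)^{-1}$.

\paragraph{Notation.}
The constants $C,c>0$ are absolute and may vary between occurrences. In
particular they do not depend on $W,g,K,E$. We put $\fp\coloneqq2W(1+g)$.

\paragraph{The Drude conductance.}
The averaged Green function of \eqref{eq:model} is $G^0=(K-E-i)^{-1}$; see
\cite{Lloyd}. Define
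\begin{equation}\label{eq:drude}
 \sD=\sD(E)\coloneqq\sup_{a\in\Z^2}\ 4\sum_{[x]=a}\sum_y|x-y|^2|G^0_{xy}|^2 .
\end{equation}
With $A$ the adjacency matrix of $\Z^2$, Appendix~\ref{app} gives the
elementary bounds
\begin{equation}\label{eq:drude-bounds}
 \sD\le32Wg^2\quad\text{always},\qquad
 \sD\le8g\quad\text{if }W=1\text{ and }K=gA .
\end{equation}

\paragraph{The conductance of a square.}
Let $n_0$ be a sufficiently large absolute constant, and put
\[
 b\coloneqq\lceil\fp^{n_0}\rceil,\qquad R_0\coloneqq b^5 .
\]
For a square $\Lambda$ of $L\times L$ blocks, let
$\dep(x)\coloneqq\dist_\infty(x,\Lambda^c)$. The \emph{frame} of $\Lambda$ is
$\{x\in\Lambda:\dep(x)\le2b\}$, and the rest of $\Lambda$ is the \emph{core}
$\Lambda^\circ$. Put $\zeta=\omega$ on the core and $\zeta=i$ on the frame, so
that the frame absorbs. Define
\begin{equation}\label{eq:sigmaL}
 \cM(\Lambda)\coloneqq4\sum_{x,y\in\Lambda\setminus\Lambda^\circ}|x-y|^2
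       \big|(K_\Lambda-E-\zeta)^{-1}_{xy}\big|^2,\qquad
 \sigma_L\coloneqq\sup_\Lambda L^{-2}\,\E\cM(\Lambda),
\end{equation}
where the supremum is over all squares of side $L$. In Landauer's description,
$\cM(\Lambda)$ measures the power dissipated when linear voltages are applied to
the frame.

\subsection{Main results}

\begin{theorem}[Localization length]\label{thm:main}
There is an absolute constant $C$ with the following property. For $E\in\R$,
put
\[
 \xi(E)\coloneqq\fp^{C}\exp\big(C\sD(E)\big).
\]
For all $x,y$, and every finite $\Omega\subset\Z^2$ containing
$\{z:|z-x|_\infty\le|y-x|_\infty\}$,
\begin{equation}\label{eq:fm}
 \E|G_\Omega(x,y;E)|^{1/8}\le Ce^{-|x-y|/\xi(E)} .
\end{equation}
For every bounded open interval $I$, with $\xi_I\coloneqq\sup_{E\in I}\xi(E)$,
\begin{equation}\label{eq:dyn}
 \E\sup_{\|f\|_\infty\le1}
 \big|\langle\delta_x,f(H)\one_I(H)\delta_y\rangle\big|
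 \le C(1+|I|)\,e^{-|x-y|/(2\xi_I)} .
\end{equation}
\end{theorem}

The bound \eqref{eq:dyn} implies dynamical localization, and pure point
spectrum with eigenfunctions decaying exponentially on the scale $\xi_I$
\cite[Chapter~7]{AW}. Rescaling, conditioning on the background, and using
\eqref{eq:drude-bounds} give the next statement.

\begin{corollary}[Anderson and block Anderson models]\label{cor:models}
At every energy, the decay length in Theorem~\ref{thm:main} is at most
\begin{enumerate}
\item[(i)] $\exp(C/\lambda)$ for the Anderson model $A+\lambda\omega$ on $\Z^2$
with $0<\lambda\le1$;
\item[(ii)] $\exp(C/\lambda^2)$ for $A+V+\lambda\omega$ with $0<\lambda\le1$,
where $V$ is any real potential independent of $\omega$;
\item[(iii)] $(2W)^C\exp(CWg^2)$ for $gA\otimes I_W+\diag(V_a)+\omega$, where
the $V_a$ are any real symmetric blocks independent of $\omega$, for example
GOE blocks.
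\end{enumerate}
\end{corollary}

For Cauchy disorder the scattering rate is of order $\lambda$, rather than
$\lambda^2$. Thus (i) has the order predicted by \eqref{eq:prediction}. The
exponent $Wg^2$ in (iii) is the one-dimensional block scale of \cite{Yin}, as
the scaling theory suggests.

\begin{theorem}[Weak localization]\label{thm:weak}
There is an absolute constant $c>0$ such that
\[
 \sigma_L\le\sD-c\log L
\]
for every multiple $L$ of $R_0$ with $R_0^2\le L\le e^{\sD}$.
\end{theorem}

Both theorems are upper bounds; we do not prove the lower bound in
\eqref{eq:prediction}. The proof needs the Cauchy component and the reality of
$K$. It does not cover purely Gaussian or bounded potentials, or GUE blocks.

\paragraph{Organization of the paper.}
Section~\ref{sec:strategy} describes the strategy and deduces both theorems
from three component estimates. Section~\ref{sec:flow} introduces the flow.
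Sections~\ref{sec:apriori} and~\ref{sec:overlap} prove the loss of conductance.
Section~\ref{sec:fm} converts a small conductance into \eqref{eq:fm}.
Appendix~\ref{app} proves \eqref{eq:drude-bounds} and \eqref{eq:dyn}.

\section{Proof strategy}\label{sec:strategy}

\subsection{Open coordinates and their resistor network}

We fix $E$ and absorb it into $K$. A \emph{configuration} on a finite set
$\Lambda$ is a complex vector $\zeta$ with $\eta\coloneqq\Im\zeta\ge0$. A
coordinate is \emph{open} if $\eta_x>0$ and \emph{closed} otherwise. Put
$G\coloneqq(K_\Lambda-\zeta)^{-1}$. A null vector of $K_\Lambda-\zeta$ vanishes
at the open coordinates. Hence $G$ exists if the restriction of
$K_\Lambda-\zeta$ to the closed coordinates is invertible. The closed values
will always have a joint density, so this holds almost surely.

By Ward's identity $G-G^*=2iG\eta G^*$, the matrix
\[
 S\coloneqq1+2i\sqrt\eta\,G\sqrt\eta,
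\]
indexed by the open coordinates, is unitary. In particular
$\|\sqrt\eta\,G\sqrt\eta\|\le1$. Since $K$ is real, $S$ is symmetric. Therefore
$P_{xy}\coloneqq|S_{xy}|^2$ is a symmetric Markov kernel. Set
\begin{equation}\label{eq:notation}
 \begin{gathered}
 \Theta\coloneqq P-1,\qquad \Gamma_x\coloneqq1-P_{xx},\qquad
 \cE(v)\coloneqq\tfrac12\sum_{x,y}P_{xy}(v_x-v_y)^2=-\langle v,\Theta v\rangle,\\
 m_p(x)\coloneqq\sum_yP_{xy}|x-y|^p,\qquad M_p\coloneqq\sum_xm_p(x),\qquad
 d_x\coloneqq\sum_yP_{xy}([y]-[x]).
 \end{gathered}
\end{equation}
Sums involving these quantities run over open coordinates. We call $M_2$ the
energy and $d_x\in\R^2$ the drift. If only the frame is open, then
$M_2=\cM(\Lambda)$. If $\zeta\equiv i$, then $M_2$ is at most about $\sD L^2$.

\subsection{The loss at one scale}

This subsection is heuristic and is not used in the proofs. Let each $\zeta_x$
perform a Brownian motion from $i$ until it reaches the real line. The final
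values are independent Cauchy variables. Along the way, $\E M_2$ decreases at a
rate proportional to $\E\sum_x|d_x|^2$.

Suppose that the energy per unit area is $\sigma$ and that the kernel $P$ jumps
over a distance $\ell$. In two dimensions, a square of side $\ell$ then contains
about $\sigma$ coordinates that are still well coupled, whatever the value of
$\ell$. If their transmission probabilities fluctuate independently, then
$|d_x|^2\approx\ell^2/\sigma$. The loss per unit area is thus of order one each
time $\ell$ doubles, and the energy is exhausted after about $\sD$ doublings.

No such independence is available, and we replace it by three arguments. First,
we slow down the coordinates with large $m_2(x)$. This keeps the energy on
edges of one prescribed length. Second, $d_x$ is the diagonal of a matrix $J$
with $\sum_y|J_{xy}|^2=m_2(x)$. Differentiating twice along the flow bounds the
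loss from below by $\sum P_{qx}|J_{xy}|^2P_{yq}$. This sum has the right size
if $|J|^2$ and $P^2$ charge the same pairs. Third, we prove this overlap. The
flow replaces two consecutive edges by one. If the new edges were typically
much weaker than the old ones, the entropy of the edges would grow quickly. It
cannot do so for long, because it is at most of order $\log\sigma$.

\subsection{Component estimates and proof of the main results}

Set
\[
 \sigma_0\coloneqq\sD+1\le9\fp^2,\qquad \sigma_*\coloneqq3^{-112}/264,\qquad
 L_*\coloneqq e^{\sqrt b},\qquad \mu\coloneqq\frac1{10(1+g)} .
\]
We choose $n_0$ last. No constant in Sections~\ref{sec:flow}--\ref{sec:fm}
depends on it. For large $n_0$,
\begin{equation}\label{eq:b-large}
 20Wb^3/R_0\le\sigma_*/4,\qquad 100\,\fp L_*^6e^{-\mu b}\le\sigma_* .
\end{equation}
For a square $\square$ of side $R$, we add a boundary allowance to its energy:
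\[
 e(\square)\coloneqq\cM(\square)+20Wb^3R .
\]
These variables are independent for disjoint squares.

\begin{lemma}[Initial estimate]\label{lem:initial}
Every square of side $R\in[R_0,L_*]$ satisfies $\E e(\square)\le\sigma_0R^2$
and $\E e(\square)^2\le C\sigma_0^2R^4$.
\end{lemma}

\begin{proposition}[Loss of conductance]\label{prop:loss}
There are absolute constants $c_1\in(0,1]$ and $C_1\ge4$ with the following
property. Let $\sigma_*\le\sigma\le\sigma_0$ and $R\ge R_0$. Suppose that
$\E e(\square)\le\sigma R^2$ for every square of side $R$. If $L\le L_*$ is a
multiple of $R$ with $L/R\ge(2\sigma_0)^{C_1}$, then
\[
 \sigma_L\le\max\{\sigma/4,\ \sigma-c_1\log(L/R)\}.
\]
\end{proposition}

\begin{proposition}[Small conductance implies decay]\label{prop:fm}
Suppose that $R\ge R_0$, $R^{10}\le L_*$, and $\E e(\square)\le\sigma_*R^2$ for
every square of side $R$. Then \eqref{eq:fm} holds with $R^{10}$ in place of
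$\xi(E)$.
\end{proposition}

These are proved in Sections~\ref{sec:locality}, \ref{sec:completion}
and~\ref{sec:fm}, respectively.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\sigma^{(k)}=2^{-k}\sigma_0$ and
$R_{k+1}=R_k\lceil(2\sigma_0)^{C_1}e^{\sigma^{(k)}/c_1}\rceil$. Let $n$ be the
first index with $\sigma^{(n)}\le\sigma_*$. Then
\[
 \log(R_n/R_0)\le C\log^2(2\sigma_0)+2\sigma_0/c_1\le C\sigma_0 .
\]
In particular $R_n^{10}\le L_*$ if $n_0$ is large. We claim that
$\E e(\square)\le\sigma^{(k)}R_k^2$ for all squares of side $R_k$, $k\le n$.
For $k=0$ this is Lemma~\ref{lem:initial}. If it holds for some $k<n$,
Proposition~\ref{prop:loss} gives $\sigma_{R_{k+1}}\le\sigma^{(k)}/4$. By
\eqref{eq:b-large}, the boundary allowance adds at most
$\sigma_*/4\le\sigma^{(k)}/4$. This proves the claim.
Proposition~\ref{prop:fm} with $R=R_n$ now gives \eqref{eq:fm}.
Appendix~\ref{app} deduces \eqref{eq:dyn}.
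\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
For large $n_0$ we have $R_0\ge(2\sigma_0)^{C_1}$, $e^{\sD}\le L_*$ and
$c_1\log R_0\ge4$. Apply Proposition~\ref{prop:loss} with $\sigma=\sigma_0$ and
$R=R_0$. Since $\log(L/R_0)\ge\frac12\log L$ and $1\le\log L\le\sD$, both terms
of the maximum are at most $\sD-\frac14c_1\log L$.
\end{proof}

\section{The closing flow and the Dirichlet principle}\label{sec:flow}

\subsection{Derivatives of the scattering matrix}

For an open coordinate $z$, define
\[
 D_z\coloneqq2i\eta_z\frac{\partial}{\partial\zeta_z},\qquad
 \bar D_z\coloneqq-2i\eta_z\frac{\partial}{\partial\bar\zeta_z},\qquad
 \Delta_z\coloneqq4\eta_z^2\frac{\partial^2}{\partial\zeta_z\partial\bar\zeta_z}.
\]
Thus $\Delta_z$ is the Laplacian of the hyperbolic plane. For real $f$, the
number $|D_zf|$ is the length of the hyperbolic gradient, and
\begin{equation}\label{eq:chain}
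 \Delta_z\varphi(f)=\varphi'(f)\Delta_zf+\varphi''(f)|D_zf|^2 .
\end{equation}

\begin{lemma}[Derivative identities]\label{lem:deriv}
For open $x,y,z$,
\begin{equation}\label{eq:DP}
 D_zP_{xy}=S_{xz}S_{zy}\overline{S_{xy}}-\delta_{xz}\delta_{yz}S_{zz},
 \qquad \Delta_zP_{xy}=\Theta_{xz}\Theta_{zy}.
\end{equation}
If $u$ is a real diagonal matrix and $J=SuS^*-u$, then
\begin{equation}\label{eq:DJ}
 D_yJ_{xx}=S_{xy}J_{yx},\qquad
 \bar D_zD_yJ_{xx}=S_{xy}J_{yz}\overline{S_{xz}}\quad(z\ne y).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi$ project onto the coordinate $z$. We have
$\partial G/\partial\zeta_z=G\Pi G$ and $D_z\eta_z=\bar D_z\eta_z=\eta_z$.
Hence
\begin{equation}\label{eq:DS}
 D_zS=S\Pi S-\tfrac12(\Pi S+S\Pi),\qquad
 \bar D_zS=\tfrac12(\Pi S+S\Pi)-\Pi .
\end{equation}
This gives the first formula in \eqref{eq:DP}. If $x,y\ne z$, then $S_{xy}$ is
holomorphic in $\zeta_z$, so $\Delta_zP_{xy}=|D_zS_{xy}|^2=P_{xz}P_{zy}$. The
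remaining entries of the second formula follow because both sides have zero row
and column sums.

Adding a constant to $u$ does not change $J$, so we may assume $\Pi u=0$. Then
\eqref{eq:DS} gives
\[
 D_zJ=S\Pi J-\tfrac12[\Pi,J],\qquad \bar D_zJ=J\Pi S^*+\tfrac12[\Pi,J].
\]
The first identity yields the first formula in \eqref{eq:DJ}. For $z\ne y$ we
have $\bar D_zS_{xy}=\frac12\delta_{xz}S_{xy}$ and
$\bar D_zJ_{yx}=J_{yz}\overline{S_{xz}}-\frac12\delta_{xz}J_{yx}$. The product
rule gives the second formula.
\end{proof}

\subsection{The flow}

Let $X$ be a set of coordinates at which $\zeta=i$ initially. Let
$r_x(t)\in[0,1]$ be adapted rates, which vanish outside $X$ and equal one on $X$
after a deterministic time. With independent standard planar Brownian motions
$\mathsf B_x$, consider
\begin{equation}\label{eq:flow}
 d\zeta_x=\sqrt{2r_x}\,\eta_x\,d\mathsf B_x,\qquad\text{with generator}\quad
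 \cL=\sum_zr_z\Delta_z .
\end{equation}
For $x\in X$, the height $\eta_x$ stays positive and eventually decays
exponentially. Hence $\zeta_x$ has a real limit. For real $k_x$, the function
$\prod_{x\in X}\exp(ik_x\Re\zeta_x-|k_x|\eta_x)$ is bounded and harmonic in each
variable, so it is a martingale. Therefore, \emph{for every choice of rates, the
limits are independent standard Cauchy variables}, conditionally on the initial
configuration. We identify them with $(\omega_x)_{x\in X}$ and say that the
flow \emph{closes} $X$. The energies $\cE(v)$ converge boundedly to those of the
final configuration.

The first assertion below is a continuous version of the single-port comparison
in \cite[Section~3]{OpenAI}.

\begin{lemma}[Dirichlet principle]\label{lem:dirichlet}
Fix the initial configuration and a real function $v$, with initial energy
$\cE_{\mathrm{in}}(v)$. Then $\cL\cE(v)=-\sum_zr_z(\Theta v)_z^2$. At every
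later time, including $t=\infty$,
\[
 \E\cE(v)\le\cE_{\mathrm{in}}(v),\qquad
 \E\cE(v)^2\le\cE_{\mathrm{in}}(v)^2+32\|v\|_\infty^2\,\cE_{\mathrm{in}}(v).
\]
\end{lemma}

\begin{proof}
The formula for $\cL\cE(v)$ follows from \eqref{eq:DP}. It gives the first
bound, and also $\E\int\sum_zr_z(\Theta v)_z^2\,dt\le\cE_{\mathrm{in}}(v)$. Put
$f_x=(v_x-v_z)S_{xz}$. Then $D_z\cE(v)=-\sum_{x,y}f_x\overline{S_{xy}}f_y$, so
\[
 |D_z\cE(v)|\le\|f\|^2=(\Theta v^2)_z-2v_z(\Theta v)_z .
\]
By \eqref{eq:chain},
$\cL\cE(v)^2\le\sum_zr_z\big[4(\Theta v^2)_z^2+16\|v\|_\infty^2(\Theta v)_z^2\big]$.
Integrate in time and use
$\cE_{\mathrm{in}}(v^2)\le4\|v\|_\infty^2\cE_{\mathrm{in}}(v)$.
\end{proof}

Let $\pi_1,\pi_2$ be the components of $x\mapsto[x]$. Since
$M_2=2\cE(\pi_1)+2\cE(\pi_2)$,
\begin{equation}\label{eq:loss}
 \cL M_2=-2Y_0,\qquad Y_0\coloneqq\sum_xr_x|d_x|^2 .
\end{equation}

\subsection{Locality and the initial estimate}\label{sec:locality}

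We use a Combes--Thomas bound, in the form of a weighted Ward estimate as in
\cite{Yin}. Let $\phi$ be a real function of the blocks. For neighbors $a,a'$,
assume that $|\phi_a-\phi_{a'}|\le\mu$, and that $\phi_a=\phi_{a'}$ unless
$\zeta=i$ on both blocks. Then, for open $x$,
\begin{equation}\label{eq:CT}
 \sum_ye^{2(\phi_y-\phi_x)}\eta_x\eta_y|G_{xy}|^2\le2 .
\end{equation}
Indeed, normalize $\phi_x=0$, and put $\psi=G\delta_x$ and
$\Sigma=\sum_y\eta_ye^{2\phi_y}|\psi_y|^2$. The imaginary part of
$\langle e^{2\phi}\psi,(K_\Lambda-\zeta)\psi\rangle=\overline{\psi_x}$ gives
$\Sigma\le|G_{xx}|+4g\sinh(\mu)\,\Sigma$. Now use $4g\sinh\mu\le\frac12$ and
$\eta_x|G_{xx}|\le1$.

\begin{lemma}[A square inside a larger system]\label{lem:local}
Let $\square\subset\Lambda$ be squares of sides $R\ge R_0$ and $L\le L_*$.
Consider a configuration on $\Lambda$ with $\zeta=\omega$ on $\square^\circ$.
Suppose that $\zeta=i$ on the frame of $\square$, and on all blocks of
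$\Lambda\setminus\square$ within maximum distance $b$ of $\square$. Then
\[
 \sum_{x\in\square}m_2(x)\le e(\square),\qquad
 \sum_{x\in\square}m_4(x)\le2R^2e(\square).
\]
\end{lemma}

\begin{proof}
Depths refer to $\square$. There are at most $4WbR$ coordinates with
$\dep(x)\le b$. For each of them, apply \eqref{eq:CT} with
$\phi_y=\mu\min\{|y-x|_\infty,b\}$. It gives
$\sum_{|y-x|_\infty\ge b}P_{xy}\le8e^{-2\mu b}$. By \eqref{eq:b-large},
$m_2(x)\le3b^2$ and $m_4(x)\le5b^4$.

Let $x$ be open with $\dep(x)>b$. Let $G^\square,S^\square$ belong to the
isolated square, and extend $\psi=G^\square\delta_x$ by zero. By \eqref{eq:CT}
with $\phi=-\mu\min\{\dep,b+1\}$, the norm of $\psi$ on $\{\dep=1\}$ is at most
$\sqrt2e^{-\mu b}$. The resolvent identity reads
$G\delta_x-\psi=-G\one_{\Lambda\setminus\square}K\psi$, and $\eta=1$ on the
support of $\one_{\Lambda\setminus\square}K\psi$. Hence
\begin{equation}\label{eq:column}
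 \|(S-S^\square)\delta_x\|\le12ge^{-\mu b}.
\end{equation}
By \eqref{eq:b-large}, replacing $S$ by $S^\square$ changes the sum of $m_2$, or
of $m_4$, over these $x$ by at most one. In the isolated square
$m_4\le2R^2m_2$. Adding the two classes of coordinates proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:initial}]
Start with $\zeta\equiv i$ on the isolated square. The preceding proof gives
$m_2(x)\le3b^2$ for $\dep(x)\le b$. For the other $x$, it gives
\eqref{eq:column} with $S=1+2iG^0$. Thus
$M_2\le\sD R^2+20Wb^3R$. Close the core, and apply Lemma~\ref{lem:dirichlet} to
$\pi_1,\pi_2$, centered so that they are bounded by $R$. Both estimates follow,
using \eqref{eq:b-large}.
\end{proof}

\section{Estimates along the adaptive flow}\label{sec:apriori}

In this section and the next we assume the hypotheses of
Proposition~\ref{prop:loss}. Fix a square $\Lambda$ of side $L$, and tile it by
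squares of side $R$. Initially put $\zeta=\omega$ on the cores of the tiles and
$\zeta=i$ elsewhere. Let $F$ be the frame of $\Lambda$, and let $X$ be the set
of open coordinates outside $F$. After $X$ is closed, $M_2=\cM(\Lambda)$.

Set
\[
 \cV\coloneqq\sigma L^2,\qquad \ell_t\coloneqq\sigma_0Re^{t/16},\qquad
 \delta\coloneqq10^{-6}.
\]
The flow starts at the time $t_0<0$ for which $\ell_{t_0}^2=\sigma/W$. Let $T$
be the largest multiple of $\delta$ with $\ell_T\le\sqrt{LR}$. Since $C_1\ge4$,
\begin{equation}\label{eq:T}
 T\ge\log(L/R).
\end{equation}
Put $\hat t=t$ for $t\le0$ and $\hat t=\delta\lfloor t/\delta\rfloor$ for
$t\ge0$. For $x\in X$, choose
\begin{equation}\label{eq:rates}
 r_x(t)\coloneqq\Big(1+\frac{m_2(x;\hat t\,)}{\ell_{\hat t}^2}\Big)^{-1}
 \quad(t<T),\qquad r_x(t)\coloneqq1\quad(t\ge T).
\end{equation}
For $t\le0$ these are smooth bounded functions of the configuration, so the
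flow is well defined. On each \emph{round} $[k\delta,(k+1)\delta)\subset[0,T)$
the rates are constant.

Expectations now include the initial configuration. Lemma~\ref{lem:local},
\eqref{eq:loss} and \eqref{eq:rates} give
\begin{equation}\label{eq:start}
 \E M_2(t)\le\cV,\qquad \E M_4(t_0)\le2R^2\cV,\qquad
 \E\sum_{x\in X}\big(r_x(t)^{-1}-1\big)\le2\cV/\ell_t^2 .
\end{equation}

\subsection{The number of open coordinates and the length of the edges}

Define
\[
 N\coloneqq\sum_{x\in X}\Gamma_x^{1/2},\qquad
 \widetilde m(x)\coloneqq\sum_yP_{xy}\min\{1,|x-y|^2/\ell_t^2\},\qquad
 Z_B\coloneqq\sum_{[x]\in B}\widetilde m(x).
\]

\begin{lemma}[Control at the scale $\ell_t$]\label{lem:scale}
For $0\le t<T$ and every deterministic square $B\subset\R^2$ of side $\ell_t$,
\[
 \E N\le4\cV/\ell_t^2,\qquad \E M_4\le C\cV\ell_t^2,\qquad
 \E Z_B^2\le C\sigma^2 .
\]
\end{lemma}

\begin{proof}
\emph{The bound on $N$.}
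By \eqref{eq:DP}, $\Delta_z\Gamma_x=-\Theta_{xz}^2$ and
$D_x\Gamma_x=S_{xx}\Gamma_x$. Thus \eqref{eq:chain} gives
$\Delta_z\Gamma_x^{1/2}\le0$ for all $z$, and
\[
 \Delta_x\Gamma_x^{1/2}
 =-\tfrac12\Gamma_x^{3/2}-\tfrac14\Gamma_x^{1/2}(1-\Gamma_x)
 \le-\tfrac14\Gamma_x^{1/2}.
\]
To allow $\Gamma_x=0$, use $(\Gamma_x+\eps)^{1/2}$ and let $\eps\downarrow0$.
Therefore $\cL N\le-\frac14N+\frac14\sum_{x\in X}(1-r_x)$. By \eqref{eq:start},
the function $y=\ell_t^2\,\E N/\cV$ satisfies $y'\le-y/8+1/2$. Since
$N\le WL^2$, we have $y(t_0)\le1$. Hence $y\le4$.

\emph{The bound on $M_4$.}
Expand $|x-y|^4$ around $z$ in
$\Delta_zM_4=\sum_{x,y}\Theta_{xz}\Theta_{zy}|x-y|^4$. Terms depending on only
one of $x,y$ sum to zero. The others give
\[
 \Delta_zM_4\le6m_2(z)^2+8|d_z|m_3(z)\le14\,m_2(z)\,m_4(z)^{1/2}.
\]
Consequently
\begin{equation}\label{eq:M4}
 \frac d{dt}\E M_4\le14(\E U\,\E M_4)^{1/2},\qquad
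 U\coloneqq\sum_zr_zm_2(z)^2 .
\end{equation}
For $t\le0$ we have $U\le\ell_t^2M_2$. Integrating \eqref{eq:M4} gives
$\E M_4(0)\le(\sqrt2R+112\ell_0)^2\cV\le C\cV\ell_0^2$.

During a round, \eqref{eq:DP} gives
\[
 \Delta_zm_2(x)=\Theta_{xz}\big(m_2(z)+2d_z\cdot([z]-[x])\big),\qquad
 D_zm_2(x)=S_{xz}\sum_yS_{zy}\overline{S_{xy}}\,|x-y|^2 .
\]
The first expression has modulus at most $|\Theta_{xz}|(2m_2(z)+|x-z|^2)$.
Since $\sum_z|\Theta_{xz}|\le2$, it follows that
$\sum_{x,z}m_2(x)|\Delta_zm_2(x)|\le5\sum_xm_2(x)^2\le5M_4$. By unitarity,
$\sum_z|D_zm_2(x)|^2\le m_4(x)$. Thus $\cL U\le12M_4$. Writing
$\bar M(t)=\sup_{0\le s\le t}\E M_4(s)$, we obtain
$\E U\le\ell_t^2\cV+12\delta\bar M$. Now \eqref{eq:M4} yields
\[
 \frac d{dt}\E M_4\le\frac{\bar M}{32}+1568\,\E U
 \le\frac{\bar M}{16}+1568\,\ell_t^2\cV .
\]
Since $\ell_t^2=\ell_0^2e^{t/8}$, Gronwall's inequality proves the bound.

\emph{The bound on $Z_B$.}
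Let $\chi(p)=\min\{1,(3-|p|)_+\}$ and $\Phi(p)=4\chi(p)\,(p,1)\in\R^3$ for
$p\in\R^2$. This map is Lipschitz and compactly supported. Moreover
$|\Phi(p)-\Phi(p')|\ge\min\{1,|p-p'|\}$ whenever $|p|\le1$. Let $v_1,v_2,v_3$ be
the components of $\Phi(([x]-p_B)/\ell_t)$, where $p_B$ is the center of $B$.
Then $Z_B\le2\sum_j\cE(v_j)$. At time $t_0$, Lemma~\ref{lem:local} gives
\[
 \cE_{\mathrm{in}}(v_j)\le C\ell_t^{-2}\sum_\square e(\square),
\]
where the sum is over the $O(\ell_t^2/R^2)$ tiles meeting the support. The right
side has mean at most $C\sigma$. By independence and Lemma~\ref{lem:initial},
its variance is at most $C\sigma_0^2R^2/\ell_t^2\le C$. Apply
Lemma~\ref{lem:dirichlet} and recall that $\sigma\ge\sigma_*$.
\end{proof}

The last estimate does not depend on $\ell_t$. This is where dimension two is
essential.

\subsection{The entropy of the edges}

For $0<\theta\le1$, put
\[
 w_{xy}\coloneqq\log\frac{1+\theta}{P_{xy}+\theta}\in[0,w_*],\qquad
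 w_*\coloneqq\log(1+1/\theta).
\]
The next quantity measures how much weaker an edge $xy$ is than the first edge
of a path $x\to z\to y$:
\begin{equation}\label{eq:D}
 \cD\coloneqq\sum_zr_z\sum_{x,y\ne z}P_{xz}P_{zy}
      \min\{|x-z|^2,|x-y|^2\}\,(w_{xy}-w_{xz})_+ .
\end{equation}

\begin{lemma}[Entropy bound]\label{lem:entropy}
There is an absolute constant $C_2$, independent of $\theta$, such that
$\int_0^T\E\cD\,dt\le C_2T\cV$ whenever $T\ge w_*$.
\end{lemma}

\begin{proof}
Let $\Psi=\sum_{x,y}|x-y|^2P_{xy}w_{xy}$, so that $0\le\Psi\le w_*M_2$. Write
$w(p)=\log\frac{1+\theta}{p+\theta}$ and $\varphi(p)=pw(p)$. Then
$w-1\le\varphi'\le w$ and $-1\le p\varphi''\le0$. For $x,y\ne z$,
\eqref{eq:chain} and \eqref{eq:DP} give
\[
 \Delta_z\varphi(P_{xy})\ge P_{xz}P_{zy}(w_{xy}-2),\qquad
 \Delta_z\varphi(P_{xz})\ge-\Gamma_zP_{xz}w_{xz}-P_{xz}.
\]
Fix $z$. Write $u_x=[x]-[z]$ and $w_x=w_{xz}$, and let $\sum'$ denote the sum
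over $x,y\ne z$ with weight $P_{xz}P_{zy}$. We obtain
\[
 \Delta_z\Psi\ge{\sum}'\big[|u_x-u_y|^2w_{xy}-|u_x|^2w_x-|u_y|^2w_y\big]-10m_2(z).
\]
With $h_{xy}=w_{xy}-\max\{w_x,w_y\}$, the bracket equals
\begin{equation}\label{eq:bracket}
 |u_x-u_y|^2h_{xy}+|u_x|^2(w_y-w_x)_++|u_y|^2(w_x-w_y)_+
 -2u_x\cdot u_y\max\{w_x,w_y\}.
\end{equation}
Only the first and last terms can be negative. For the last one,
\[
 {\sum}'u_x\cdot u_y\max\{w_x,w_y\}
 =\int_0^{w_*}\Big(|d_z|^2-\Big|\sum_{x:\,w_x\le s}P_{xz}u_x\Big|^2\Big)ds
 \le w_*|d_z|^2 .
\]
For the first one, note that
$(h_{xy})_-\le\log_+(P_{xy}/P_{xz})+\log_+(P_{xy}/P_{zy})$. Since
$\log_+^2s\le s$,
\[
 {\sum}'\log_+^2(P_{xy}/P_{zy})\le\sum_{x\ne z}P_{xz}\sum_yP_{xy}=\Gamma_z .
\]
Also $\sum'|u_x-u_y|^4\le16m_4(z)$. By symmetry and Cauchy--Schwarz,
\[
 {\sum}'|u_x-u_y|^2(h_{xy})_-\le8(\Gamma_zm_4(z))^{1/2}.
\]
Finally, $w_{xy}-w_x=h_{xy}+(w_y-w_x)_+$. Hence the positive parts of the first
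two terms in \eqref{eq:bracket} dominate the summand of \eqref{eq:D}. Summing
with the weights $r_z$ gives
\[
 \cD\le\cL\Psi+10M_2+8(NM_4)^{1/2}+2w_*Y_0 .
\]
Take expectations and integrate over $[0,T]$. By \eqref{eq:start} and
\eqref{eq:loss}, the first and last terms contribute at most $w_*\cV$ each. By
Lemma~\ref{lem:scale}, the other two contribute at most $CT\cV$.
\end{proof}

\subsection{A lower bound on the drift}

Let $J^{j}=S\pi_jS^*-\pi_j$ for $j=1,2$, and put
$|J_{xy}|^2\coloneqq|J^1_{xy}|^2+|J^2_{xy}|^2$. These matrices are Hermitian.
Since $J^j=[S,\pi_j]S^*$,
\begin{equation}\label{eq:Jrow}
 (J^1_{xx},J^2_{xx})=d_x,\qquad \sum_y|J_{xy}|^2=m_2(x).
\end{equation}
Together with $Y_0$ from \eqref{eq:loss}, consider
\[
 Y_1\coloneqq\sum_{x,y}r_xr_yP_{xy}|J_{xy}|^2,\qquad
 Y_2\coloneqq\sum_{x,y,z}r_xr_yr_zP_{xy}|J_{yz}|^2P_{zx}.
\]

\begin{lemma}[From $Y_2$ to the loss]\label{lem:bochner}
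If $\mathcal I$ is a round and $\mathcal I'$ is its first half, then
$\int_{\mathcal I'}\E Y_2\,dt\le C\int_{\mathcal I}\E Y_0\,dt$.
\end{lemma}

\begin{proof}
We first show that, with the rates held fixed,
\begin{equation}\label{eq:hierarchy}
 \cL Y_0\ge2Y_1-4Y_0,\qquad \cL Y_1\ge Y_2-8Y_1-3Y_0 .
\end{equation}
It suffices to treat one component $j$, which we suppress. Put
$f_{xy}=D_yd_x=S_{xy}J_{yx}$. By \eqref{eq:DP},
$\cL d_x=\sum_z\Theta_{xz}r_zd_z$. Thus
$\cL Y_0=2\langle rd,\Theta\,rd\rangle+2Y_1$, and $\|\Theta\|\le2$ gives the
first inequality.

For $z\ne y$, the operators $\Delta_z$ and $D_y$ commute, so
\[
 \Delta_z|f_{xy}|^2\ge|\bar D_zf_{xy}|^2+2\Re\big(\overline{f_{xy}}\,D_y\Delta_zd_x\big).
\]
For $z=y$, Bochner's formula in curvature $-1$ gives
\[
 \Delta_y|f_{xy}|^2\ge-2|f_{xy}|^2+2\Re\big(\overline{f_{xy}}\,D_y\Delta_yd_x\big).
\]
Multiply by $r_xr_yr_z$ and sum. By \eqref{eq:DJ}, the terms
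$|\bar D_zf_{xy}|^2$ produce $Y_2$ without its terms $y=z$. The omitted terms
add up to at most $Y_0$. Next,
\[
 D_y\cL d_x=\sum_z\Theta_{xz}r_zf_{zy}
   +S_{xy}\big(S\diag(rd)S^*\big)_{yx}-\delta_{xy}S_{yy}r_yd_y .
\]
In the $\ell^2$ norm with weights $r_xr_y$, these three arrays have norms at
most $2\sqrt{Y_1}$, $\sqrt{Y_0}$ and $\sqrt{Y_0}$, while $f$ has norm
$\sqrt{Y_1}$. Therefore $\cL Y_1\ge Y_2-Y_0-6Y_1-4\sqrt{Y_0Y_1}$, which proves
\eqref{eq:hierarchy}.

Let $h$ decrease linearly from one to zero on $\mathcal I$. Take expectations in
\eqref{eq:hierarchy}, multiply by $h$ and $h^2$ respectively, and integrate by
parts. The boundary terms are nonpositive, and we obtain
\[
 2\int h\,\E Y_1\le(\delta^{-1}+4)\int\E Y_0,\qquad
 \int h^2\,\E Y_2\le(2\delta^{-1}+8)\int h\,\E Y_1+3\int\E Y_0 .
\]
Since $h\ge\frac12$ on $\mathcal I'$, the lemma follows.
\end{proof}

\section{The overlap estimate and the loss of conductance}\label{sec:overlap}

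\subsection{The overlap estimate}

\begin{lemma}[Overlap]\label{lem:overlap}
There is an absolute constant $c_0\in(0,\sigma_*]$ with the following property.
Define $\cD$ with $\theta=c_0/\sigma$. Let $t\in[0,T)$ satisfy
\[
 \ell_t\le c_0L,\qquad \E M_2(t)\ge\cV/4,\qquad \E\cD(t)\le4C_2\cV .
\]
Then $\E\,(Y_0+Y_2)(t)\ge c_0^2L^2$.
\end{lemma}

\begin{proof}
Throughout this proof, positions are measured in units of $\ell_t$, and all the
quantities $m_p,d,J,\cD,Y_0,Y_2$ are rescaled accordingly. Put
$\langle\,\cdot\,\rangle=\ell_t^2\cV^{-1}\E$. Partition the plane into unit
squares $B$. The hypotheses, \eqref{eq:start} and Lemma~\ref{lem:scale} give
\begin{equation}\label{eq:normalized}
 \begin{gathered}
 \tfrac14\le\langle M_2\rangle\le1,\qquad
 \langle M_4\rangle+\langle N\rangle+\langle\cD\rangle\le C,\qquad
 \av{\sum_BZ_B^2}\le C\sigma,\\
 \big\langle\#\{x\in X:r_x<\eps\}\big\rangle\le4\eps\qquad(0<\eps\le\tfrac12).
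 \end{gathered}
\end{equation}
Our goal is $\langle Y_0+Y_2\rangle\ge c_0\theta$. We write $o(1)$ for a bound
that tends to zero as $c_0\to0$ with the auxiliary parameters $\eps,\eps_j,k,k'$
fixed, uniformly in everything else.

\medskip\noindent\emph{Step 1: regular coordinates carry the energy.}
For $s\ge1$,
\begin{equation}\label{eq:trunc}
 m_2(x)\le s^2\widetilde m(x)+s^{-2}m_4(x).
\end{equation}
Let $F^+$ be the set of open coordinates within distance one of $F$. It meets
$O(L/\ell_t)$ unit squares, so
$\langle\sum_{F^+}\widetilde m\rangle\le C\ell_t/L\le Cc_0$. By
\eqref{eq:trunc}, $\langle\sum_{F^+}m_2\rangle=o(1)$. On $X$ we use
Cauchy--Schwarz and $m_2^2\le m_4$, and obtain
\begin{equation}\label{eq:slow}
 \av{\sum_{x:\,r_x<\eps}m_2(x)}\le C\eps^{1/2}+o(1).
\end{equation}
Define
\[
 \cG_\eps\coloneqq\{x\in X\setminus F^+:\ r_x\ge\eps,\ \ m_2(x)\ge\eps,\ \
                   m_4(x)\le m_2(x)/\eps\}.
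\]
If $m_2(x)<\eps$, then $m_2(x)\le(\eps\Gamma_xm_4(x))^{1/3}$, because
$m_2^2\le\Gamma m_4$. By H\"older's inequality, such $x\in X$ carry energy at
most $\eps^{1/3}N^{2/3}M_4^{1/3}$. The coordinates violating the last condition
carry at most $\eps M_4$. Hence
\begin{equation}\label{eq:regular}
 \av{\sum_{x\notin\cG_\eps}m_2(x)}\le C\eps^{1/3}+o(1).
\end{equation}
On $\cG_\eps$ we have $m_2\le\eps^{-1}$ and $m_4\le\eps^{-2}$. Also
$\widetilde m\ge\eps^2/4$ there, by \eqref{eq:trunc} with $s^2=2/\eps$.

\medskip\noindent\emph{Step 2: weak edges carry little energy.}
We claim that, for every fixed $k$,
\begin{equation}\label{eq:weak}
 \av{\sum_{x,y}P_{xy}|x-y|^2\,\one(P_{xy}\le k\theta)}=o(1).
\end{equation}
Pairs with an endpoint outside $\cG_\eps$ are controlled by \eqref{eq:regular}.
Pairs with $|x-y|>1/\eps$ contribute at most $\eps^2M_4$. A unit square $B$
contains at most $4\eps^{-2}Z_B$ elements of $\cG_\eps$. So there are at most
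$C\eps^{-6}\sum_BZ_B^2$ remaining pairs, and each contributes at most
$k\theta\eps^{-2}$. Since $\theta\sigma=c_0$, the left side of \eqref{eq:weak}
is at most $C\eps^{1/3}+Ck\eps^{-8}c_0+o(1)$. As $\eps$ is arbitrary, the claim
follows.

\medskip\noindent\emph{Step 3: a second step rarely weakens an edge.}
For $k>2$, let
\[
 \cR(\eps,k)\coloneqq\sum_{q,x,z}P_{qx}P_{xz}\,
  \one\big(r_x\ge\eps,\ |x-q|\ge\eps,\ |z-q|\ge\eps\big)\,
  \one\big(P_{qz}\le\max\{\theta,P_{qx}/k\}\big).
\]
The terms with $P_{qx}\le k\theta$ contribute $o(1)$ by \eqref{eq:weak}. In each
remaining term, $P_{qz}+\theta\le2P_{qx}/k$. Then $q\ne x$, $z\ne x$, and
$w_{qz}-w_{qx}\ge\log(k/2)$. Comparison with \eqref{eq:D} gives
\begin{equation}\label{eq:drop}
 \langle\cR(\eps,k)\rangle\le\frac C{\eps^3\log(k/2)}+o(1).
\end{equation}

\medskip\noindent\emph{Step 4: a sum of order one.}
By \eqref{eq:regular}, we can fix $\eps_1$ so that
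$\langle\sum_{\cG_{\eps_1}}m_2\rangle\ge1/5$ for all small $c_0$. There is
$\eps_2\in(0,\eps_1]$ such that every $x\in\cG_{\eps_1}$ with $|d_x|\le\eps_2$
satisfies
\begin{equation}\label{eq:spread}
 \sum_qP_{qx}\,\one\big(|x-q|\ge\eps_2,\ |y-q|\ge\eps_2\big)\ge\eps_2
 \qquad\text{for every }y .
\end{equation}
Indeed, the law of the jump from $x$ has second moment at least $\eps_1$ and
fourth moment at most $\eps_1^{-2}$. If no $\eps_2$ worked, a sequence of such
laws would converge to a law with mean zero and positive second moment, carried
by the origin and at most one other point. No such law exists.

If $\langle Y_0\rangle\ge\eps_1^2\eps_2^2/10$, the goal holds for small $c_0$.
Otherwise, the coordinates of $\cG_{\eps_1}$ with $|d_x|>\eps_2$ carry energy at
most $Y_0/(\eps_1\eps_2)^2$. So
$\cG\coloneqq\{x\in\cG_{\eps_1}:|d_x|\le\eps_2\}$ satisfies
$\langle\sum_{\cG}m_2\rangle\ge1/10$. By \eqref{eq:spread} and \eqref{eq:Jrow},
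\begin{equation}\label{eq:Tsum}
 \langle\cT\rangle\ge\frac{\eps_2}{10},\qquad
 \cT\coloneqq\sum_{q,x,y}P_{qx}|J_{xy}|^2\,
     \one\big(x\in\cG,\ |x-q|\ge\eps_2,\ |y-q|\ge\eps_2\big).
\end{equation}

\medskip\noindent\emph{Step 5: the terms of $\cT$ with $P_{qy}\le\theta$.}
Let $\cT'$ be the sum of these terms, and let $\eps_3\le\eps_2$. For fixed $q$
and $j$, define diagonal matrices by
\[
 \begin{gathered}
 \rho_x=P_{qx},\qquad u_x=\pi_j(x)-\pi_j(q),\qquad
 f_x=\one(x\in\cG,\ |x-q|\ge\eps_2),\\
 \chi_z=\one(r_z\ge\eps_3,\ \eps_3\le|z-q|\le\eps_3^{-1}),\qquad
 h_y=\one(|y-q|\ge\eps_2,\ P_{qy}\le\theta).
 \end{gathered}
\]
Then $\cT'=\sum_{q,j}\|\rho^{1/2}fJ^jh\|_\HS^2$. Since constants cancel in $J^j$,
\[
 J^j=Su\chi S^*+Su(1-\chi)S^*-u .
\]
Accordingly $\cT'\le3(\cT_1+\cT_2+\cT_3)$, where $\cT_i$ is obtained by
replacing $J^j$ with the $i$th term. By \eqref{eq:weak},
$\langle\cT_3\rangle=o(1)$.

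Since $\|S^*h\|\le1$,
\[
 \cT_2\le\sum_{x\in\cG}\sum_{q,z}P_{qx}P_{xz}|z-q|^2(1-\chi_z).
\]
The terms with $|z-q|<\eps_3$ contribute at most $\eps_3^2M_2/\eps_1$. Those
with $|z-q|>\eps_3^{-1}$ contribute at most $16\eps_3^2M_4$. For the terms with
$r_z<\eps_3$, use $\sum_qP_{qx}|z-q|^2\le2\eps_1^{-1}+2|x-z|^2$, and note that
$|x-z|\ge1$ if $z\in F$. They contribute at most
\[
 \frac2{\eps_1}\#\{z\in X:r_z<\eps_3\}+\frac4{\eps_1}\sum_{z:\,r_z<\eps_3}m_2(z).
\]
Thus \eqref{eq:normalized} and \eqref{eq:slow} give
\begin{equation}\label{eq:T2}
 \langle\cT_2\rangle\le C\eps_1^{-1}\eps_3^{1/2}+o(1).
\end{equation}

The term $\cT_1$ contains interference between different intermediate
coordinates. We treat it by level sets of $\rho$. Let $\Pi_s=\one(\rho>s)$, so
that $\|\rho^{1/2}M\|_\HS^2=\int_0^\infty\|\Pi_sM\|_\HS^2\,ds$ for any matrix
$M$. Inserting $\Pi_{s/k}+(1-\Pi_{s/k})$ after the first factor $S$ gives
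\[
 \|\Pi_sfSu\chi S^*h\|_\HS^2
 \le2\|\Pi_{s/k}u\chi S^*h\|_\HS^2+2\|\Pi_sfS(1-\Pi_{s/k})u\chi\|_\HS^2 .
\]
Each norm on the right contains only one factor $S$. Integration in $s$
therefore yields
\[
 \|\rho^{1/2}fSu\chi S^*h\|_\HS^2
 \le2k\sum_{z,y}\rho_zu_z^2\chi_zP_{zy}h_y
   +2\sum_{x,z}(\rho_x-k\rho_z)_+\,f_xP_{xz}u_z^2\chi_z .
\]
Summing over $q,j$, we find, for all $k,k'>2$,
\begin{equation}\label{eq:T1}
 \cT_1\le2\eps_3^{-2}\big(k\,\cR(\eps_3,k')+\cR(\eps_3,k)\big).
\end{equation}

\medskip\noindent\emph{Step 6: conclusion.}
By \eqref{eq:Jrow}, the terms of $\cT$ with $r_y<\eps_3$ or $r_q<\eps_3$ add up
to at most
\begin{equation}\label{eq:Tslow}
 \big(1+\eps_1^{-1}\eps_2^{-2}\big)\sum_{z:\,r_z<\eps_3}m_2(z).
\end{equation}
Choose $\eps_3$ small, then $k$ large, then $k'$ large, and finally $c_0$ small.
By \eqref{eq:slow}, \eqref{eq:drop}, \eqref{eq:T2} and \eqref{eq:T1}, the
averages of $\cT'$ and of \eqref{eq:Tslow} then add up to at most $\eps_2/20$.
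Every other term of $\cT$ has $r_q,r_x,r_y\ge\eps_3$ and $P_{qy}>\theta$. Hence
\eqref{eq:Tsum} gives $\langle Y_2\rangle\ge\eps_3^3\,\theta\,\eps_2/20$, which
is at least $c_0\theta$ for small $c_0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:loss}}\label{sec:completion}

If $\E M_2(T)\le\cV/4$, then $\E\cM(\Lambda)\le\sigma L^2/4$ by
\eqref{eq:loss}. Otherwise $\E M_2(t)\ge\cV/4$ throughout $[0,T]$. Take
$\theta=c_0/\sigma$. Choose $C_1$ so large that
\[
 \sqrt{R/L}\le c_0,\qquad \log(L/R)\ge\log(1+\sigma_0/c_0).
\]
Then $\ell_T\le c_0L$, and $T\ge w_*$ by \eqref{eq:T}. By
Lemma~\ref{lem:entropy}, the times with $\E\cD>4C_2\cV$ have measure at most
$T/4$. Thus Lemma~\ref{lem:overlap} applies on a set of measure at least $T/4$
contained in the first halves of the rounds. Lemma~\ref{lem:bochner} gives
$\int_0^T\E Y_0\,dt\ge cTL^2$. By \eqref{eq:loss} and \eqref{eq:T},
\[
 \E\cM(\Lambda)\le\cV-2\int_0^T\E Y_0\,dt\le\big(\sigma-c_1\log(L/R)\big)L^2 .
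\]
The square $\Lambda$ was arbitrary. \qed

\section{From small conductance to fractional moments}\label{sec:fm}

We prove Proposition~\ref{prop:fm}. We first obtain a large power of decay by
crossing concentric annuli, and then apply a finite-volume iteration.

\subsection{Averaging over Cauchy variables}

\begin{lemma}\label{lem:cauchy}
Let $G$ be the resolvent of a configuration with $\zeta=i$ on $X$, and let $G'$
be the resolvent after closing $X$. For $0<s<1$, a vector $f$, and
$\Im\alpha\le0$,
\begin{align}
 |G_{xy}|^s&\le\E|G'_{xy}|^s,\label{eq:submean}\\
 \E|\langle f,G'f\rangle-\alpha|^s
   &\le|\langle f,Gf\rangle-\alpha|^s/\cos(\pi s/2).\label{eq:kolmogorov}
\end{align}
In particular, $\E|G'_{xy}|^{1/2}\le C$ for $x,y\in X$.
\end{lemma}

\begin{proof}
For an affine function $p$, we have $\E\log|p(\omega_z)|\ge\log|p(i)|$, with
equality if $p$ has no zero in the open upper half-plane. By Cramer's rule,
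$G_{xy}$ is a ratio of affine functions of each $\zeta_z$, and the denominator
has no such zero. Close one coordinate at a time and use Jensen's inequality.
This proves \eqref{eq:submean}.

The second bound is Kolmogorov's inequality. We may assume $\Im\alpha<0$. The
function $\Phi=-i(\langle f,Gf\rangle-\alpha)$ is holomorphic in
$(\zeta_x)_{x\in X}$ and has positive real part. Hence $\Re\Phi^s$ is a positive
local martingale along the flow, and $\Re\Phi^s\ge\cos(\pi s/2)|\Phi|^s$.
Fatou's lemma gives \eqref{eq:kolmogorov}. The last assertion follows by
polarization from $\|\sqrt\eta\,G\sqrt\eta\|\le1$.
\end{proof}

\subsection{Decay across concentric annuli}

Fix $x$. Let $k$ be the least integer with $3^k\ge R^7$. Let
$B_0\subset\dots\subset B_k$ be concentric squares of sides $3^jR$, with
$x\in B_0^\circ$. Let $G^{(j)}$ be the resolvent on $B_k$ with $\zeta=\omega$ on
$B_j^\circ$ and $\zeta=i$ elsewhere. Put $\alpha_j=G^{(j)}_{xx}$, and write
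$\E_j$ for expectation conditional on $\omega|_{B_j^\circ}$. We claim that
\begin{equation}\label{eq:annulus}
 \E_j(\Im\alpha_{j+1})^{1/4}\le3^{-28}(\Im\alpha_j)^{1/4},\qquad 0\le j<k .
\end{equation}

If $\Im\alpha_j=0$, then $\alpha_{j+1}=\alpha_j$ by \eqref{eq:kolmogorov}.
Suppose that $\Im\alpha_j>0$. By Schur's formula,
$\alpha_j=(\overline{s_j}-\omega_x)^{-1}$, where $\Im s_j>0$ and $s_j$ does not
depend on the value at $x$. Define $s_{j+1}$ in the same way. In configuration
$j+1$, reopen the coordinate $x$ by setting $\zeta_x=s_j$. The resulting value
of $\Gamma_x$ is
\begin{equation}\label{eq:gamma}
 \gamma\coloneqq\frac{4\,\Im s_j\,\Im s_{j+1}}{|\overline{s_{j+1}}-s_j|^2}
  =\frac{4\,\Im\alpha_j\,\Im\alpha_{j+1}}{|\alpha_{j+1}-\overline{\alpha_j}|^2}.
\end{equation}
Let $v=\big(1-2\dist_\infty(\cdot,B_j)/(3^jR)\big)_+$. In this configuration $x$
is the only open coordinate where $v\ne0$, so $\gamma=\cE(v)$.

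We reach this configuration from configuration $j$, with $\zeta_x=s_j$, in two
stages. First close the cores of the $8\cdot9^j$ squares of side $R$ that tile
$B_{j+1}\setminus B_j$. At this stage Lemma~\ref{lem:local} gives
\[
 \cE(v)\le\frac4{9^jR^2}\sum_\square e(\square)
          +\sum_{y\in B_j,\ z\notin B_{j+1}}P_{yz}.
\]
Apply \eqref{eq:CT} with $\phi=-\mu\min\{\dist_\infty(\cdot,B_{j+1}^c),b\}$. By
\eqref{eq:b-large}, the last sum is at most $\sigma_*$. The variables
$e(\square)$ are independent of $\omega|_{B_j^\circ}$, so
$\E_j\cE(v)\le33\sigma_*$. Second, close the remaining open coordinates of
$B_{j+1}^\circ\setminus\{x\}$. Lemma~\ref{lem:dirichlet} gives
$\E_j\gamma\le33\sigma_*$.

Put $\beta=|\alpha_{j+1}-\overline{\alpha_j}|/(2\Im\alpha_j)$. Then
$\E_j\beta^{2/3}\le2$ by \eqref{eq:kolmogorov}, and
$\Im\alpha_{j+1}/\Im\alpha_j=\gamma\beta^2$ by \eqref{eq:gamma}. H\"older's
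inequality gives
\[
 \E_j(\gamma\beta^2)^{1/4}\le(33\sigma_*)^{1/4}\,2^{3/4}=3^{-28},
\]
which is \eqref{eq:annulus}.

Let $F$ now denote the frame of $B_k$, and put $\psi=G^{(k)}\delta_x$. Ward's
identity gives $\Im\alpha_k=\sum_{q\in F}|\psi_q|^2$. Since
$\E|\alpha_0|^{1/4}\le C$, we conclude that
\begin{equation}\label{eq:power}
 \E|\psi_q|^{1/2}\le C3^{-28k},\qquad q\in F .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:fm}}

We use a finite-volume iteration of the type in \cite{ASFH}. Let $B^+$ be $B_k$
enlarged by one layer of blocks. Its side is at most $R^9$. Suppose that
$B^+\subset\Omega$ and $y\in\Omega\setminus B^+$, and let $G=H_\Omega^{-1}$.
Extending $\psi$ by zero, we have
\[
 H_\Omega\psi=\delta_x+(i-\omega)\one_F\psi+\one_{B^+\setminus B_k}K\psi .
\]
Apply $G$ and evaluate at $y$. Then use the identity
$G=\widetilde G+G(\omega-i)\one_{B^+}\widetilde G$, where $\widetilde G$ is the
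resolvent on $\Omega$ with $\omega$ replaced by $i$ on $B^+$. This gives
\[
 |G_{xy}|\le\sum_{q\in F}\ \sum_{z,z'\in B^+}
 |\psi_q|\,(1+g+|\omega_z|)\,(1+|G_{zz'}|)\,(1+|\omega_{z'}|)\,|\widetilde G_{z'y}| .
\]
Raise this to the power $1/8$ and condition on the potential outside $B^+$. The
last factor is then fixed, and $\psi$ is independent of the conditioning. Apply
H\"older's inequality to the other four factors, using \eqref{eq:power} and
Lemma~\ref{lem:cauchy}. Finally apply \eqref{eq:submean} to $\widetilde G$.
Since $B^+$ has at most $4W9^kR^2$ coordinates,
\[
 \E|G_{xy}|^{1/8}
 \le C\fp\,(W9^kR^2)^3\,3^{-7k}\max_{z\in B^+}\E|G_{zy}|^{1/8}
 \le\frac{C\fp^4}R\max_{z\in B^+}\E|G_{zy}|^{1/8}.
\]
For large $n_0$ the last prefactor is at most $1/e$. Each application moves the
first index by at most $R^9$. Under the assumption on $\Omega$ in
Theorem~\ref{thm:main}, we can apply the inequality $n$ times whenever
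$nR^9<|x-y|_\infty$. The last expectation is bounded by Lemma~\ref{lem:cauchy}.
Hence $\E|G_{xy}|^{1/8}\le Ce^{-|x-y|/R^{10}}$. \qed

\appendix
\section{The Drude conductance and eigenfunction correlators}\label{app}

\begin{proof}[Proof of \eqref{eq:drude-bounds}]
We have $[G^0,\pi_j]=-G^0[K,\pi_j]G^0$, with $\|G^0\|\le1$ and
$\|[K,\pi_j]\|\le2g$. Hence $\sum_y|x-y|^2|G^0_{xy}|^2\le8g^2$, which gives the
first bound. For $K=gA$, put $\epsilon(p)=2g(\cos p_1+\cos p_2)$. This function
has two intervals of monotonicity in $p_j$, and $|\partial_j\epsilon|\le2g$. By
Plancherel's identity,
\[
 \sum_yy_j^2|G^0_{0y}|^2
 =\int\frac{(\partial_j\epsilon)^2}{((\epsilon-E)^2+1)^2}\frac{dp}{(2\pi)^2}
 \le\frac{4g}{2\pi}\int_\R\frac{ds}{(s^2+1)^2}=g .\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:dyn}]
We recall the rank-one argument of \cite{Aizenman}. Let $(E_n,\psi_n)$ be the
normalized eigenpairs of $H_\Omega$, whose spectrum is almost surely simple. Fix
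all variables except $\omega_x$, and write $G_{xx}(E)=(s(E)-\omega_x)^{-1}$.
Neither $s(E)$ nor $G_{yx}/G_{xx}$ depends on $\omega_x$. The eigenvalues with
$\psi_n(x)\ne0$ are the solutions of $s(E)=\omega_x$. At such a point,
$|s'|=|\psi_n(x)|^{-2}$ and $\psi_n(y)/\psi_n(x)=G_{yx}/G_{xx}$. Let $\tau=1/8$.
Changing variables from $\omega_x$ to $E$ gives
\[
 \E_{\omega_x}\sum_{E_n\in I}|\psi_n(x)|^{2-\tau}|\psi_n(y)|^\tau
 =\int_I\frac{|G_{yx}/G_{xx}|^\tau}{\pi(1+s(E)^2)}\,dE
 \le C\int_I\E_{\omega_x}|G_{yx}|^\tau\,dE,
\]
because $(1+s^2)^{-1}\le C\,\E|s-\omega_x|^{-\tau}$. By H\"older's and Jensen's
inequalities, together with $\sum_n|\psi_n(y)|^2=1$,
\[
 \E\sum_{E_n\in I}|\psi_n(x)\psi_n(y)|
 \le\Big(C\int_I\E|G_{xy}|^\tau\,dE\Big)^{1/(2-\tau)}.
\]
For large $\Omega$, \eqref{eq:fm} bounds this by the right side of
\eqref{eq:dyn}. As $\Omega\uparrow\Z^2$, the operators $H_\Omega$ converge to
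$H$ in the strong resolvent sense. Their spectral measures for the pair
$\delta_x,\delta_y$ therefore converge weakly. Total variation on the open set
$I$ is lower semicontinuous, and Fatou's lemma completes the proof.
\end{proof}

\end{document}
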